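\documentclass[preprint,12pt,authoryear]{elsarticle}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\vt}{\vartheta}

\begin{document}

\begin{frontmatter}

\title{Estimation of Nonparametric Gaussian Mixtures in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study estimation of the density of $X=\theta+Z$ in $\R^d$, where $Z$ is standard Gaussian and the law of $\theta$ is unknown and need not be discrete. We construct an estimator that reaches $L_1$-accuracy $\eps$ with $\poly(d,K,1/\eps)$ observations and arithmetic operations whenever the $\chi^2$-information between $\theta$ and $X$ is at most $K-1$. In particular, the cost is polynomial when $\theta$ lies in a union of $k$ balls of constant radius, a model for which the known bounds were quasi-polynomial. The method applies nuclear norm penalization to a sequence of covariance matrices that are only approximately of low rank. Together with a minimax lower bound, it shows that mixtures over an arbitrary parameter set can be estimated in polynomial time as soon as they can be estimated from polynomially many observations.
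\end{abstract}

\end{frontmatter}

\section{Introduction}\label{intro}

Let $X$ be a random vector in $\R^d$ of the form
\begin{align}\label{model}
X=\theta+Z,\qquad \theta\sim\Gamma,\quad Z\sim\cN(0,I_d),
\end{align}
where $\theta$ and $Z$ are independent and $\Gamma$ is an unknown probability measure. The density of $X$ is the Gaussian location mixture
$$
p_\Gamma(x)=\int\f_\theta(x)\,d\Gamma(\theta),
$$
where $\f$ is the standard normal density and $\f_\theta=\f(\cdot-\theta)$. We want to estimate $p_\Gamma$ in the $L_1$-norm from independent copies of $X$, at a computational cost that is polynomial in the dimension. The complexity of $\Gamma$ will be measured by
\begin{align}\label{kappa}
\kappa(\Gamma)=\iint\frac{\f_\theta(x)^2}{p_\Gamma(x)}\,dx\,d\Gamma(\theta).
\end{align}
Thus $\kappa(\Gamma)-1$ is the $\chi^2$-information between $\theta$ and $X$. Equivalently, $\kappa(\Gamma)$ is the nuclear norm of the uncentered covariance operator of the random function $\f_\theta/p_\Gamma$ in $L_2(p_\Gamma)$. If $\Gamma$ has $k$ atoms, this operator has rank at most $k$ and $\kappa(\Gamma)\le k$. For continuous $\Gamma$ the rank is infinite, while the nuclear norm can remain small.

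Statistical guarantees for general $\Gamma$ are available for the nonparametric maximum likelihood estimator, see \cite{SG}. Efficient algorithms in high dimension have mostly been developed for mixtures with $k$ atoms. For fixed $k$ and bounded atoms, \cite{DWYZ} determine the minimax rate and \cite{HC} attain it in polynomial time. For growing $k$, \cite{DK20} give a quasi-polynomial algorithm. \cite{LL} introduce recursive projections of moment tensors and use them to cluster separated mixtures. \cite{DK25} develop this technique into a $\poly(d,k,1/\eps)$ density estimator for atoms in a ball of radius $O(\sqrt{\log k})$. Most recently, \cite{DD} obtain density estimation bounds that are polynomial jointly in $k$ for mixtures with a common spherical covariance.

Much less is known for continuous $\Gamma$. \cite{GKL} assume that $\Gamma$ is carried by $k$ balls of radius $\rho\ge1$, which covers noisy observations of a low-dimensional manifold. Their algorithm returns a sampler at cost
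\begin{align}\label{gkl}
d^{\,O((\rho^6+\log^3(1/\eps))\log^4(1/\eps))}.
\end{align}
It requires $\eps$ to be smaller than $1/d$, $1/\rho$, the inverse radius of the support, and a lower bound on the mass of $\rho$-balls centered in the support. \cite{CKMM} derive a quasi-polynomial density estimator from this approach. \cite{GKL} ask whether the condition on the mass can be removed and the exponent improved. They also suggest that going below quasi-polynomial cost would require a method specific to finite mixtures. Discretization does not transfer the finite case: $m$ atoms drawn from $\Gamma$ approximate $p_\Gamma$ within $\sqrt{\kappa(\Gamma)/m}$, but an algorithm for $m$ atoms uses more than $m$ observations, and its guarantee does not survive an error of this size.

To our knowledge, the existence of a polynomial algorithm for continuous mixtures has been open, even for $k=\rho=1$. Our results are the following.
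\begin{enumerate}
\item We estimate $p_\Gamma$ to accuracy $\eps$ at cost $\poly(d,K,1/\eps)$ under the sole condition $\kappa(\Gamma)\le K$ (Theorem~\ref{th:main}). For $k$ balls of radius $\rho$, this replaces \eqref{gkl} by $\poly(d,k,e^{\rho^2},1/\eps)$, with no condition on the masses or positions of the balls.
\item We show that, for every $\Theta\subset\R^d$, if some estimator handles all mixtures over $\Theta$ to constant accuracy with $n$ observations, then ours handles them to accuracy $\eps$ at cost $\poly(d,n,1/\eps)$ (Corollary~\ref{cor:nogap}).
\end{enumerate}

Our starting point is the method of \cite{KLT15} for a low-rank covariance function in white noise. They project the data on a finite-dimensional space and penalize the empirical covariance by its nuclear norm. The noise then enters only through one spectral norm, and a bound on the trace can take the place of a bound on the rank. We apply this estimator once per coordinate and let its range define the next projection space. Recursions of this type appear in \cite{Ose}, \cite{LL} and \cite{DK25}, and the refinement of centers along decreasing noise levels is taken from \cite{GKL}. The additional ingredients are a bound on $\tr(\Sigma^{1/2})$ that keeps the recursion small at infinite rank, and fitting steps that are not disturbed by the mass of $\Gamma$ far from the current centers.

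\section{Definitions and notations}\label{defs}

We write $|\cdot|$ for the Euclidean norm, $B(z,t)$ for a closed ball, and $\|\cdot\|_1$ for the $L_1$-norm with respect to the Lebesgue measure. The nuclear, spectral and Frobenius (Hilbert--Schmidt) norms are $\|\cdot\|_*$, $\|\cdot\|_\infty$ and $\|\cdot\|_F$. The notation $\poly(x_1,\dots,x_j)$ stands for a quantity bounded by $C(x_1\cdots x_j)^C$ with an absolute constant $C$. The \emph{cost} of a procedure is the number of observations plus the number of operations. We work in real arithmetic. Elementary functions and draws of uniform or normal variables count as one operation, and the eigendecomposition of a symmetric $N\times N$ matrix counts as $N^3$.

Let $\gamma_D$ be the standard Gaussian measure on $\R^D$ and let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. Set
$$
L_t(x)=\f_t(x)/\f(x)=\exp(\langle t,x\rangle-|t|^2/2).
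$$
Then $\int L_t^2\,d\gamma_D=e^{|t|^2}$, $\int L_t^4\,d\gamma_D=e^{6|t|^2}$, and in dimension one $L_t=\sum_{j\ge0}t^jh_j/\sqrt{j!}$.

Fix integers $r,l\ge1$ and put $h=(h_0,\dots,h_{l-1})^\top$. A \emph{chain} on $\R^D$ is a vector function $F=F_D$ obtained from $F_0=1$ by
\begin{align}\label{chain}
G_i(x_1,\dots,x_i)=F_{i-1}(x_1,\dots,x_{i-1})\otimes h(x_i),\qquad F_i=U_i^\top G_i,
\end{align}
where each matrix $U_i$ has between $1$ and $r$ orthonormal columns. The components of $G_i$ are orthonormal in $L_2(\gamma_i)$, and so are those of $F_i$. We can write $F(x)=M_D(x_D)\cdots M_1(x_1)$, where the $M_i$ are matrices of polynomials of degree less than $l$. Hence, for signed measures $\nu_i$ on $\R^2$ with known moments, the matrix $\int F(x)F(x')^\top\prod_id\nu_i(x_i,x_i')$ is the last term of the recursion
\begin{align}\label{transfer}
S_0=1,\qquad S_i=\int M_i(z)S_{i-1}M_i(z')^\top d\nu_i(z,z'),
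\end{align}
and it is computed in $\poly(D,r,l)$ operations.

The first lemma is the usual splitting of a Gaussian observation, see for instance \cite{LDWR}.

\begin{lemma}\label{lem:split}
Let $X\sim\cN(\theta,I_d)$. Without knowing $\theta$, one can generate from $X$:
\begin{itemize}
\item[(i)] independent vectors with laws $\cN(\theta,\sigma_j^2I_d)$, if $\sum_j\sigma_j^{-2}\le1$;
\item[(ii)] a vector with law $\cN(H(\theta-c),I_D)$, for given $c\in\R^d$ and a $D\times d$ matrix $H$ with $\|H\|_\infty\le1$, and two independent such vectors if $\|H\|_\infty^2\le1/2$.
\end{itemize}
If $\theta\sim\Gamma$ and $\|H\|_\infty\le1$, the law $\Pi$ of $H(\theta-c)$ satisfies $\kappa(\Pi)\le\kappa(\Gamma)$.
\end{lemma}

\begin{proof}
For (i), add to copies of $X$ a centered Gaussian vector with covariance $(\mathrm{diag}(\sigma_j^2)-{\bf 1}{\bf 1}^\top)\otimes I_d$, which is non-negative definite by the Cauchy--Schwarz inequality. For (ii), add $\cN(0,I_D-HH^\top)$ noise to $H(X-c)$. To get two vectors, first apply (i) with $\sigma_1^2=\sigma_2^2=2$ and use the noise covariance $I_D-2HH^\top$. The last claim is the data processing inequality for the $\chi^2$-divergence.
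\end{proof}

The next lemma collects the properties of $\kappa$ that we need.

\begin{lemma}\label{lem:kappa}
\begin{itemize}
\item[(i)] If $\Gamma$ is carried by $k$ balls of radius $\rho\ge0$, then $\kappa(\Gamma)\le ke^{5\rho^2}$.
\item[(ii)] For all $t,w>0$, the set $E=\{\theta:\Gamma(B(\theta,t))<w\}$ satisfies
$$\Gamma(E)^2\le\kappa(\Gamma)(w+e^{-t^2/8}).$$
\item[(iii)] Let $g:\R^d\to\R^N$ be measurable with $|g|\le B$. Set $b(\theta)=\int g\f_\theta$ and $\Sigma=\int bb^\top d\Gamma$. Then $\tr(\Sigma^{1/2})\le B\sqrt{\kappa(\Gamma)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p=p_\Gamma$. (i) Decompose $\Gamma=\sum_aw_a\Gamma_a$, with each probability measure $\Gamma_a$ carried by one ball. Since $p\ge w_ap_{\Gamma_a}$, we have $\kappa(\Gamma)\le\sum_a\kappa(\Gamma_a)$. If $m$ is the mean of $\Gamma_a$, Jensen's inequality gives $p_{\Gamma_a}\ge e^{-\rho^2/2}\f_m$. Moreover, $\int\f_\theta^2/\f_m=e^{|\theta-m|^2}\le e^{4\rho^2}$ on the support of $\Gamma_a$.

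(ii) We have $\Gamma(E)=\iiint{\bf 1}_E(\theta)\,\f_\theta\f_{\theta'}p^{-1}\,dx\,d\Gamma(\theta)d\Gamma(\theta')$. Split $\f_\theta\f_{\theta'}$ into its powers $1/4$ and $3/4$, and use $\int(\f_\theta\f_{\theta'})^{1/2}=e^{-|\theta-\theta'|^2/8}$. By the Cauchy--Schwarz inequality,
$$
\Gamma(E)^2\le\int_E\int e^{-|\theta-\theta'|^2/8}d\Gamma(\theta')d\Gamma(\theta)\cdot\int\frac{(\int\f_\theta^{3/2}d\Gamma)^2}{p^2}\,dx.
$$
The first factor is at most $w+e^{-t^2/8}$. The second is at most $\kappa(\Gamma)$, because $(\int\f_\theta^{3/2}d\Gamma)^2\le p\int\f_\theta^2d\Gamma$.

(iii) Let $\lambda_a$ be the positive eigenvalues of $\Sigma$, with orthonormal eigenvectors $v_a$. The functions $f_a=\lambda_a^{-1/2}\langle v_a,b\rangle$ are orthonormal in $L_2(\Gamma)$. Put $m_a(x)=p(x)^{-1}\int f_a(\theta)\f_\theta(x)d\Gamma(\theta)$. Then
$$
\sqrt{\lambda_a}=\int f_a\langle v_a,b\rangle\,d\Gamma=\int\langle v_a,g\rangle\,m_a\,p\,dx.
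$$
By Bessel's inequality, $\sum_a\langle v_a,g\rangle^2\le B^2$ and $\sum_am_a^2\le p^{-2}\int\f_\theta^2d\Gamma$. Summing over $a$ and applying the Cauchy--Schwarz inequality gives the claim.
\end{proof}

Finally, we recall the regret bound of \cite{Zin}. It involves no concavity assumption.

\begin{lemma}\label{lem:sgd}
Let $\cA$ be a closed convex set of symmetric matrices with Frobenius diameter at most $\Delta$. Starting from $A_1\in\cA$, let $A_{j+1}$ be the projection on $\cA$ of $A_j+\tau\Xi_j$, where $\tau=\Delta/(v\sqrt n)$. Assume that, given the past, $\Xi_j$ has mean $\Psi(A_j)$ and $\|\Xi_j\|_F$ has second moment at most $v^2$. Let $\hat A$ be chosen uniformly among $A_1,\dots,A_n$. Then, for every $A_*\in\cA$,
$$
\E\langle\Psi(\hat A),A_*-\hat A\rangle\le\Delta v/\sqrt n.
$$
\end{lemma}

\begin{proof}
Take expectations in
$$\|A_{j+1}-A_*\|_F^2\le\|A_j-A_*\|_F^2-2\tau\langle\Xi_j,A_*-A_j\rangle+\tau^2\|\Xi_j\|_F^2$$
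and sum over $j$.
\end{proof}

For the two sets $\cA$ used below, the projection is obtained from one eigendecomposition.

\section{Nuclear norm penalized estimator and its approximation error}\label{sec:chain}

In this section, $\Pi$ is a probability measure on $\R^D$ with $\kappa(\Pi)\le K$. We observe independent pairs $(Y,Y')$ such that, given a latent vector $t\sim\Pi$, the vectors $Y$ and $Y'$ are independent with law $\cN(t,I_D)$. For $R\ge1$, define $T:L_2(\Pi)\to L_2(\gamma_D)$ by
$$
Tf=\int_{|t|\le R}f(t)L_t\,d\Pi(t).
$$
Note that $\|T\|_F^2\le e^{R^2}$. We look for a chain whose span nearly contains the image of the unit ball under $T$. The measure $\Pi$ may put most of its mass outside $B(0,R)$.

Given $\eta,\delta\in(0,1)$, set
$$
\mu=\frac{\eta^2e^{-4R^2}}{5D},\quad l=\Big\lceil\log_2\frac1\mu\Big\rceil,\quad r=\Big\lceil\frac{4Kl}{\mu^3}\Big\rceil,\quad B=\frac{\sqrt{rl}}{\mu},\quad n=\Big\lceil\frac{16DB^4}{\mu^2\delta}\Big\rceil.
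$$
Suppose that $F_{i-1}$, and hence $G_i$, has been constructed. Put $\bar G_i=G_i{\bf 1}\{|G_i|\le B\}$, viewed as a function on $\R^D$. From $n$ new pairs, compute
$$
\Sigma_{i,n}=\frac1{2n}\sum_{j=1}^n\big(\bar G_i(Y_j)\bar G_i(Y_j')^\top+\bar G_i(Y_j')\bar G_i(Y_j)^\top\big)
$$
and the penalized estimator
\begin{align}\label{lasso}
\hat\Sigma_i=\mathop{\rm argmin}_{A\ge0}\big(\|\Sigma_{i,n}-A\|_F^2+\mu\|A\|_*\big).
\end{align}
As in \cite{KLT11}, $\hat\Sigma_i$ is the positive part of $\Sigma_{i,n}-(\mu/2)I$. If its rank is between $1$ and $r$, let the columns of $U_i$ be an orthonormal basis of its range. Otherwise, let $U_i$ be the first coordinate vector. This defines $F_i$ by \eqref{chain}.

\begin{theorem}\label{th:chain}
The construction has cost $\poly(D,K,e^{R^2},1/\eta,1/\delta)$. Let $P$ be the orthogonal projector in $L_2(\gamma_D)$ on the span of the components of $F$. Then, with probability at least $1-\delta$,
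$$
\|(I-P)T\|_\infty\le\eta.
$$
\end{theorem}

\begin{proof}
The bound on the cost follows from the choice of the parameters. Fix $i$ and condition on the previous steps. Let $b(t)=\int G_iL_t\,d\gamma_D$ and $\bar b(t)=\int\bar G_iL_t\,d\gamma_D$. By conditional independence of $Y$ and $Y'$, the mean of $\Sigma_{i,n}$ is $\Sigma_i=\int\bar b\bar b^\top d\Pi$. Also, $\E\|\Sigma_{i,n}-\Sigma_i\|_F^2\le B^4/n$. By Chebyshev's inequality and the union bound, with probability at least $1-\delta$,
\begin{align}\label{event}
\|\Sigma_{i,n}-\Sigma_i\|_\infty\le\mu/4,\qquad i=1,\dots,D.
\end{align}
The rest of the proof is deterministic on this event.

By Weyl's inequality, the rank of $\hat\Sigma_i$ is at most the number of eigenvalues of $\Sigma_i$ exceeding $\mu/4$. Lemma~\ref{lem:kappa}(iii) therefore gives
\begin{align}\label{rank}
\mathrm{rank}(\hat\Sigma_i)\le\frac{2\,\tr(\Sigma_i^{1/2})}{\sqrt\mu}\le\sqrt{\frac{4Kl}{\mu^3}\,r}\le r.
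\end{align}
Thus the range of $U_i$ contains that of $\hat\Sigma_i$. With $Q_i=I-U_iU_i^\top$, we get $Q_i\Sigma_{i,n}Q_i\le(\mu/2)I$, and so $Q_i\Sigma_iQ_i\le\mu I$.

Next we bound the effect of truncation. Since $\int|G_i|^2d\gamma_D\le rl$, we have $\gamma_D(|G_i|>B)\le\mu^2$. For a unit vector $v$ and $|t|\le R$, H\"older's inequality with exponents $2,4,4$ yields
$$
|\langle v,b(t)-\bar b(t)\rangle|\le\int|\langle v,G_i\rangle|\,L_t\,{\bf 1}\{|G_i|>B\}\,d\gamma_D\le e^{3R^2/2}\sqrt\mu.
$$
Combining the last two bounds, we find that for all $f\in L_2(\Pi)$,
\begin{align}\label{step}
\Big|\int_{|t|\le R}f(t)\,Q_ib(t)\,d\Pi(t)\Big|^2\le4e^{3R^2}\mu\int_{|t|\le R}f^2d\Pi.
\end{align}

Let $P_i$ and $P_i'$ be the projectors in $L_2(\gamma_i)$ on the spans of $F_i$ and $G_i$, extended to $L_2(\gamma_D)$ by tensoring with the identity. Then $P_0=I$, $P_D=P$ and $P_i\le P_i'\le P_{i-1}$. Hence $I-P$ is the sum of the mutually orthogonal projectors $P_{i-1}-P_i'$ and $P_i'-P_i$, $1\le i\le D$. Let $f$ have norm at most one. For $|t|\le R$,
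$$
\|(P_{i-1}-P_i')L_t\|^2\le e^{|t|^2-t_i^2}\sum_{j\ge l}\frac{t_i^{2j}}{j!}\le2^{-l}e^{2R^2}\le\mu e^{2R^2},
$$
and the same bound follows for $\|(P_{i-1}-P_i')Tf\|^2$. Furthermore,
$$
(P_i'-P_i)L_t=\langle Q_ib(t),G_i\rangle\otimes L_{(t_{i+1},\dots,t_D)}.
$$
Expand the last factor in an orthonormal basis, with coefficients $\ell_a(t)$. They satisfy $\sum_a\ell_a(t)^2\le e^{R^2}$ for $|t|\le R$. Applying \eqref{step} to each function $f\ell_a$ and summing over $a$, we obtain $\|(P_i'-P_i)Tf\|^2\le4e^{4R^2}\mu$. Altogether, $\|(I-P)Tf\|^2\le5De^{4R^2}\mu=\eta^2$.
\end{proof}

The square root in \eqref{rank} is essential. The truncation level $B$ has to grow like $\sqrt r$, so the elementary bound $\tr(\Sigma_i)\le B^2$ would only control the rank by a large multiple of $r$.

\section{Estimation of a single location}\label{sec:loc}

Theorem~\ref{th:chain} has polynomial cost only for $R$ of order $\sqrt{\log(dK/\eps)}$. We therefore need centers at this distance from the typical values of $\theta$, whereas an observation is at distance about $\sqrt d$. Throughout this section, $\kappa(\Gamma)\le K$ and
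$$
0<w\le1/4,\qquad\Lambda=\log(1/w),\qquad R=90\sqrt\Lambda.
$$
We fix a point $\theta_0$ such that
\begin{align}\label{dense}
\Gamma\big(B(\theta_0,6\sqrt\Lambda)\big)\ge w.
\end{align}

We first describe one refinement step. Its input consists of $\sigma\ge1$, a center $c\in\R^d$, a vector $V\sim\cN(\theta_0,\sigma^2I_d)$, and copies of $X$ independent of $V$. Let $m=\lceil R^2\rceil$, $D=md$, and let $J:\R^d\to\R^D$ be the isometry $Jz=(z,\dots,z)/\sqrt m$. Set
$$
\vt=J(\theta-c)/\sigma,\qquad\vt_0=J(\theta_0-c)/\sigma,
$$
and denote by $\Pi$ the law of $\vt$. By Lemma~\ref{lem:split}, we can turn $V$ into $Y\sim\cN(\vt_0,I_D)$. We can also turn a copy of $X$ into a draw from $p_\Pi$, or into a pair with latent vector $\vt/2$. Proceed as follows.
\begin{enumerate}
\item Apply Theorem~\ref{th:chain} to the law of $\vt/2$, with radius $R$, $\eta=w^{20}$ and $\delta=w$. Let $F$ be the resulting chain and $r$ its number of components.
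\item For $A\in\cA=\{A\ge I/(2r),\ \tr(A)=1\}$, the function $q_A=(F^\top AF)\f$ is a probability density. Apply Lemma~\ref{lem:sgd} with $\Xi_j=FF^\top/(F^\top A_jF)$ evaluated at a new draw from $p_\Pi$, and with $\Delta=2$, $v=2r$, $n=16r^2$. Put $\hat q=q_{\hat A}$.
\item Let $\hat q_i$ be the conditional density, under $\hat q$, of the $i$th coordinate given that the preceding ones equal $Y_1,\dots,Y_{i-1}$. Compute
$$
s_i=\sqrt e\int\sin(z)\,\hat q_i(z)\,dz,\quad i=1,\dots,D,
$$
and return $c'=c+\sigma J^\top s$.
\end{enumerate}
The denominators in these formulas are nonzero polynomials, so they are almost surely nonzero. Each $s_i$ is a ratio of two integrals given by \eqref{transfer}. The total cost is $\poly(d,K,1/w)$. Quadratic models such as $q_A$ are studied by \cite{MBR}. The proof below uses the optimality property of log-optimal portfolios \citep{BC88} and an affinity argument in the style of \cite{BC91}.

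\begin{proposition}\label{prop:step}
If \eqref{dense} holds and $|c-\theta_0|\le\sigma R$, then $|c'-\theta_0|\le\sigma R/2$ with probability at least $1-5w$.
\end{proposition}

\begin{proof}
Let $S=B(\vt_0,6\sqrt\Lambda)$, so that $\Pi(S)\ge w$ and $S\subset B(0,2R)$. Let $\Pi_S$ be $\Pi$ conditioned on $S$, and set $g=\int\sqrt{\f_\vt}\,d\Pi_S(\vt)$. Then $\int g^2\le1$. Since $\sqrt{\f_\vt}=e^{-|\vt|^2/8}L_{\vt/2}\sqrt\f$, we have $g=(Tf)\sqrt\f$ for a function $f$ of norm at most $w^{-1/2}$. Condition on a chain for which the conclusion of Theorem~\ref{th:chain} holds. There is then a function $g_*=\langle a,F\rangle\sqrt\f$ with
\begin{align}\label{gstar}
|a|\le1,\qquad\int(g-g_*)^2\le w^{39}.
\end{align}

Put $z_0=\int(\vt-\vt_0)d\Pi_S$, so that $|z_0|^2\le36\Lambda$, and consider the sets
$$
E_1=\{y:\langle y-\vt_0,z_0\rangle\ge-19\Lambda\},\qquad E_2=\{4(g-g_*)^2\le w^{37}\f_{\vt_0}\}.
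$$
Chernoff's bound gives $\PP(Y\notin E_1)\le w$, and \eqref{gstar} gives $\PP(Y\notin E_2)\le4w^2\le w$. For $y\in E_1$,
$$
\int\log\frac{\f_\vt(y)}{\f_{\vt_0}(y)}\,d\Pi_S(\vt)\ge\langle y-\vt_0,z_0\rangle-18\Lambda\ge-37\Lambda.
$$
By Jensen's inequality, $g^2\ge w^{37}\f_{\vt_0}$ and $p_\Pi\ge w^{38}\f_{\vt_0}$ on $E_1$. Consequently,
\begin{align}\label{dom}
p_\Pi\,g_*^2\ge w^{75}\f_{\vt_0}^2/4\qquad\text{on }E_1\cap E_2.
\end{align}

The matrix $A_*=aa^\top/2+(2-|a|^2)I/(2r)$ belongs to $\cA$, and $q_{A_*}\ge g_*^2/2$. In step 2 we have
$$\langle\Psi(A),A_*-A\rangle=\int p_\Pi\,q_{A_*}/q_A-1.$$
Lemma~\ref{lem:sgd} thus gives $\E\int p_\Pi g_*^2/\hat q\le4$. By \eqref{dom} and the independence of $Y$ and $\hat q$,
$$
\E\Big[{\bf 1}_{E_1\cap E_2}(Y)\frac{\f_{\vt_0}(Y)}{\hat q(Y)}\Big]\le16w^{-75}\le w^{-77}.
$$
By Markov's inequality, $\hat q(Y)\ge w^{78}\f_{\vt_0}(Y)$ outside an event of conditional probability at most $3w$.

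Now let $\beta_i=\int(\hat q_i\f_{\vt_{0,i}})^{1/2}\in(0,1]$. This quantity depends on $Y$ only through $Y_1,\dots,Y_{i-1}$. Successive conditioning shows that
$$
\Big(\frac{\hat q(Y)}{\f_{\vt_0}(Y)}\Big)^{1/2}\prod_{i=1}^D\beta_i^{-1}=\prod_{i=1}^D\frac1{\beta_i}\Big(\frac{\hat q_i(Y_i)}{\f_{\vt_{0,i}}(Y_i)}\Big)^{1/2}
$$
has mean one. It therefore exceeds $1/w$ with probability at most $w$. Counting also the possible failure of Theorem~\ref{th:chain}, we conclude that with probability at least $1-5w$ we have $\prod_i\beta_i\ge w^{40}$, and hence $\sum_i(1-\beta_i)\le40\Lambda$.

Since $\sqrt e\int\sin(z)\f_u(z)dz=\sin u$ and $\|\hat q_i-\f_{\vt_{0,i}}\|_1^2\le8(1-\beta_i)$, this implies
$$
\sum_{i=1}^D(s_i-\sin\vt_{0,i})^2\le320e\Lambda\le(R/3)^2.
$$
Finally, $|\vt_0|\le R$ and $|\vt_{0,i}|\le R/\sqrt m\le1$, so that $|\sin\vt_{0,i}-\vt_{0,i}|\le|\vt_{0,i}|/6$. Thus $|s-\vt_0|\le R/3+R/6$. It remains to note that $c'-\theta_0=\sigma J^\top(s-\vt_0)$.
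\end{proof}

The error in step 3 does not depend on the size of the chain. This is what allows the step to be repeated.

\begin{theorem}\label{th:loc}
There is a procedure of cost $\poly(d,K,1/w)$ that, given $X_0\sim\cN(\theta_0,I_d)$ and independent copies of $X$, returns a point $\hat\theta$ with the following property. If \eqref{dense} holds, then $|\hat\theta-\theta_0|\le90\sqrt\Lambda$ with probability at least $1-6dw$.
\end{theorem}

\begin{proof}
Let $j_0=\lceil\log_2(2d)\rceil\le d$. Using Lemma~\ref{lem:split}(i), split $X_0$ into independent vectors $V_0\sim\cN(\theta_0,2I_d)$ and $V_j\sim\cN(\theta_0,4^jI_d)$, $1\le j\le j_0$. Start from $c=V_0$. By Gaussian concentration, $|V_0-\theta_0|\le\sqrt{2d}+2\sqrt\Lambda\le2^{j_0}R$ with probability at least $1-w$. For $j=j_0,\dots,1$, apply the refinement step with $\sigma=2^j$, $V=V_j$ and new copies of $X$. Proposition~\ref{prop:step} applies conditionally on the earlier steps. The last center is within $R$ of $\theta_0$ with probability at least $1-(5j_0+1)w$.
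\end{proof}

\section{Estimation of the density}\label{sec:density}

Let $K\ge1$ and $0<\eps<1$. Set
$$
w=\frac{\eps^6}{10^6Kd},\quad\Lambda=\log\frac1w,\quad\beta=\sqrt{Kw},\quad N=\Big\lceil\frac{2\Lambda}w\Big\rceil,\quad R_1=93\sqrt\Lambda.
$$
The estimator is built in three stages, each using new observations.

First, apply Theorem~\ref{th:loc} to each of $N$ observations, with separate auxiliary samples. Denote the outputs by $c_1,\dots,c_N$ and put $q_0=N^{-1}\sum_j\f_{c_j}$.

Second, for each $j$, apply Theorem~\ref{th:chain} to the law of $t=(\theta-c_j)/\sqrt2$, with radius $R_1$, $\eta=\beta e^{-R_1^2/2}/(2N^{3/2})$ and $\delta=w/N$. Let $F^{(j)}$ be the resulting chain. To return to the noise level of the data, define for $f\in L_2(\gamma_d\otimes\gamma_d)$
$$
(\mathcal Cf)(x)=\int f\Big(\frac{x+z}{\sqrt2},\frac{x-z}{\sqrt2}\Big)d\gamma_d(z).
$$
Being a conditional expectation, $\mathcal C$ is a contraction into $L_2(\gamma_d)$. It satisfies $\mathcal C(L_t\otimes L_t)=L_{\sqrt2t}$. Let $u(x)$ be the vector of all the functions
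$$
\f_{c_j}(x)\,\mathcal C\big(F^{(j)}_a\otimes F^{(j)}_b\big)(x-c_j),
$$
where $1\le j\le N$ and $a,b$ run over the components of $F^{(j)}$. It can be evaluated by \eqref{transfer}. Since $q_0\ge\f_{c_j}/N$, we have $\int|u|^2/q_0\le\nu$, where $\nu=N\dim(u)$.

Third, for $A\in\cA=\{A\ge0,\ \|A\|_F\le e^{2R_1^2}\}$, define
$$
W_A=\big(u^\top Au+W_0^2\big)^{1/2},\qquad W_0=\beta\big(q_0^2+|u|^2/\nu\big)^{1/2}.
$$
Apply Lemma~\ref{lem:sgd} with
$$
\Xi_j=\frac{uu^\top}{W_{A_j}^2}(X_j)-\frac{uu^\top}{W_{A_j}q_0}(X_j'),
$$
where $X_j$ is a new observation and $X_j'$ is drawn from $q_0$. The first term has Frobenius norm at most $\nu/\beta^2$. The norm of the second is at most $\sqrt\nu|u|/(\beta q_0)$, whose second moment under $q_0$ is at most $\nu^2/\beta^2$. We can therefore take $v=2\nu/\beta^2$, $\Delta=2e^{2R_1^2}$ and $n=\lceil(\Delta v/\beta)^2\rceil$. Our estimator is
$$
\hat p=W_{\hat A}.
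$$
We fit the square root of a quadratic form because it is positive everywhere. This limits the influence of the mass missed by the centers, whatever the dimension of $u$.

\begin{theorem}\label{th:main}
Let $K\ge1$ and $0<\eps<1$. The estimator $\hat p$ is constructed, and can be evaluated at any point, at cost $\poly(d,K,1/\eps)$. For every probability measure $\Gamma$ on $\R^d$ with $\kappa(\Gamma)\le K$,
$$
\PP\big(\|\hat p-p_\Gamma\|_1>\eps\big)\le\eps.
$$
\end{theorem}

\begin{proof}
The bound on the cost follows from Theorems~\ref{th:chain} and \ref{th:loc}, since $e^{R_1^2}$ is a fixed power of $1/w$.

{\it Coverage.} Let $\pi$ be the $\Gamma$-measure of the set of points farther than $R_1$ from all the centers. Consider a point $\theta$ with $\Gamma(B(\theta,3\sqrt\Lambda))\ge w$. Every point of this ball satisfies \eqref{dense}. By Theorem~\ref{th:loc}, each center lies within $R_1$ of $\theta$ with probability at least $w(1-6dw)\ge w/2$, independently of the others. So $\theta$ is missed with probability at most $e^{-Nw/2}\le w$. By Lemma~\ref{lem:kappa}(ii), the remaining points have measure at most $\sqrt{2Kw}$. Hence
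\begin{align}\label{cover}
\E\pi\le w+\sqrt2\beta\le3\beta.
\end{align}

{\it Approximation.} Partition the covered points into Borel sets $S_j\subset B(c_j,R_1)$. Put $p_j=\int_{S_j}\f_\theta\,d\Gamma$ and $p_0=\sum_{j\ge1}p_j$. Then $p_\Gamma-p_0$ is non-negative and has integral $\pi$. Let $\Omega$ be the event that the conclusion of Theorem~\ref{th:chain} holds for all $N$ chains, so that $\PP(\Omega)\ge1-w$. Until the end of the next step, we condition on the first two stages and assume that $\Omega$ holds.

Fix $j$, write $t=(\theta-c_j)/\sqrt2$, and let $k_j=\int_{S_j}L_t\otimes L_t\,d\Gamma(\theta)$. Then $p_j(x)=\f_{c_j}(x)(\mathcal Ck_j)(x-c_j)$. As an operator on $L_2(\gamma_d)$, $k_j$ equals $TMT^*$, where $M$ is multiplication by an indicator function. Therefore,
$$
\|k_j-Pk_jP\|_F\le2\|(I-P)T\|_\infty\|T\|_F\le2\eta e^{R_1^2/2}=\beta N^{-3/2}.
$$
The kernel $Pk_jP$ is a combination of the orthonormal functions $F_a^{(j)}\otimes F_b^{(j)}$. Its coefficient vector has norm at most $\|k_j\|_F\le\Gamma(S_j)e^{R_1^2}$. Apply $\mathcal C$, use $q_0\ge\f_{c_j}/N$, and sum over $j$ by the triangle inequality. This gives a function $f_*=\langle a_*,u\rangle$ with
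\begin{align}\label{approx}
|a_*|\le e^{R_1^2},\qquad\int(f_*-p_0)^2/q_0\le\beta^2.
\end{align}

{\it Fit.} Let $A_*=a_*a_*^\top\in\cA$ and $W_*=W_{A_*}=(f_*^2+W_0^2)^{1/2}$. For $A\in\cA$ and $W=W_A$,
\begin{align}\label{minty}
\langle\Psi(A),A_*-A\rangle=\int\Big(\frac{W_*^2}{W^2}-1\Big)(p_\Gamma-W)\ge\int\Big(\frac{W_*^2}{W^2}-1\Big)(p_0-W)-\pi.
\end{align}
We claim that for all $x,y\ge0$,
\begin{align}\label{elem}
(x^2-1)(y-1)\ge\tfrac12(y-1)^2-2(x-y)^2.
\end{align}
If $(x-1)(y-1)\ge0$, the left-hand side is at least $(x-1)(y-1)\ge\frac12(y-1)^2-\frac12(x-y)^2$. Otherwise, $|x-1|+|y-1|=|x-y|$. In that case write the left-hand side as $2(x-1)(y-1)+(x-1)^2(y-1)$. The first term is at least $-\frac12(x-y)^2$, and the second is at least $-(x-y)^2$ because $y\ge0$. Since $(y-1)^2\le(x-y)^2$, the claim follows.

Use \eqref{elem} in \eqref{minty} with $x=W_*/W$ and $y=p_0/W$:
$$
\langle\Psi(A),A_*-A\rangle\ge\frac12\int\frac{(p_0-W)^2}W-2\int\frac{(W_*-p_0)^2}W-\pi.
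$$
We have $|W_*-p_0|\le|f_*-p_0|+W_0$ and $W\ge W_0\ge\beta q_0$. Also, $\int W_0\le(\int W_0^2/q_0)^{1/2}\le\sqrt2\beta$. By \eqref{approx},
$$
\int\frac{(W_*-p_0)^2}W\le\frac2\beta\int\frac{(f_*-p_0)^2}{q_0}+2\int W_0\le5\beta.
$$
Set $\chi=\int(p_0-\hat p)^2/\hat p$. Lemma~\ref{lem:sgd} now shows that the conditional expectation of $\chi$ is at most $2\pi+22\beta$.

{\it Conclusion.} Together with \eqref{cover}, this gives $\E[(\chi+\pi){\bf 1}_\Omega]\le31\beta$. As $\beta\le\eps^3/1000$,
$$
\PP(\chi+\pi>\eps^2/9)\le w+279\beta/\eps^2\le\eps.
$$
By the Cauchy--Schwarz inequality, $x=\|\hat p-p_0\|_1$ satisfies $x^2\le\chi\int\hat p\le\chi(1+x)$, so that $x\le\chi+\sqrt\chi$. If $\chi+\pi\le\eps^2/9$, it follows that $\|\hat p-p_\Gamma\|_1\le\pi+\chi+\sqrt\chi\le\eps$.
\end{proof}

The estimator also provides a sampler. Indeed, $\int\hat p^2/q_0\le M_0:=\nu e^{2R_1^2}+2$. With $M=M_0/\eps$, the function $\min(\hat p,Mq_0)$ is within $\eps$ of $\hat p$ in $L_1$. If $\eps\le1/4$ and $\|\hat p-p_\Gamma\|_1\le\eps$, rejection sampling from $q_0$ then produces a draw from a density within $4\eps$ of $p_\Gamma$, after at most $2M$ trials on average.

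Theorem~\ref{th:main} and Lemma~\ref{lem:kappa}(i) answer the questions of \cite{GKL} recalled in the Introduction.

\begin{corollary}\label{cor:balls}
Let $\Gamma$ be any probability measure carried by $k$ unknown balls of radius $\rho$ in $\R^d$. With $K=ke^{5\rho^2}$, the estimator $\hat p$ has cost $\poly(d,k,e^{\rho^2},1/\eps)$ and satisfies $\|\hat p-p_\Gamma\|_1\le\eps$ with probability at least $1-\eps$.
\end{corollary}

The cost is thus polynomial in $d,k,1/\eps$ up to radii of order $\sqrt{\log(dk/\eps)}$. For a support covered by $C^m$ balls of constant radius, which is the manifold condition of \cite{GKL}, it is $\poly(d,C^m,1/\eps)$. The case $\rho=0$ gives arbitrary finite mixtures, although our claim of novelty concerns continuous $\Gamma$.

\section{Minimax lower bound}\label{sec:lower}

We now show that, over any parameter set, a bound on $\kappa$ is forced by statistical considerations alone. For a Borel set $\Theta\subset\R^d$, let $n(\Theta)$ be the smallest $n\ge1$ for which some estimator $\tilde p_n$, based on $n$ observations and of unrestricted computational cost, satisfies
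$$
\sup_{\Gamma:\,\Gamma(\Theta)=1}\E\|\tilde p_n-p_\Gamma\|_1\le1/2.
$$
The next statement follows from a standard hypercube argument, see Chapter~2 of \cite{Tsy}.

\begin{theorem}\label{th:lower}
If $n=n(\Theta)$ is finite, then $\Theta$ is covered by fewer than $8n$ balls of radius $\rho_n=\sqrt{8\log(128n)}$. In particular, $\kappa(\Gamma)\le(128n)^{41}$ for every $\Gamma$ carried by $\Theta$.
\end{theorem}

\begin{proof}
Suppose that no such covering exists. Then $\Theta$ contains $8n$ points at mutual distances greater than $\rho_n$. Label them $z_{i,b}$ with $1\le i\le m=4n$ and $b\in\{0,1\}$, and let $C_{i,b}$ be their Voronoi cells. A vector with law $\cN(z_{i,b},I_d)$ falls outside $C_{i,b}$ with probability at most $8ne^{-\rho_n^2/8}=1/16$. For $\omega\in\{0,1\}^m$, let $\Gamma_\omega$ be uniform on the points $z_{i,\omega_i}$. Then
$$
\|\tilde p_n-p_{\Gamma_\omega}\|_1\ge\sum_{i,b}\Big|\int_{C_{i,b}}\tilde p_n-\frac{{\bf 1}\{\omega_i=b\}}m\Big|-\frac18.
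$$
Draw $\omega$ uniformly and condition on the indices $i$ of the components that generate the $n$ observations. At least $3n$ indices do not occur. For each of them, $\omega_i$ is independent of the data, so the two corresponding terms have total expectation at least $1/m$. The average risk is thus at least $3/4-1/8>1/2$, a contradiction. The bound on $\kappa$ follows from Lemma~\ref{lem:kappa}(i).
\end{proof}

Combining Theorems~\ref{th:main} and \ref{th:lower} gives our second main result.

\begin{corollary}\label{cor:nogap}
Let $\Theta\subset\R^d$ satisfy $n(\Theta)\le n$. With $K=(128n)^{41}$, the estimator $\hat p$ has cost $\poly(d,n,1/\eps)$, and $\PP(\|\hat p-p_\Gamma\|_1>\eps)\le\eps$ for every $\Gamma$ carried by $\Theta$. The estimator uses no information on $\Theta$ other than $n$.
\end{corollary}

Theorem~\ref{th:lower} also shows that the dependence on $k$ and $\rho$ in Corollary~\ref{cor:balls} has the right form. If $\Theta$ consists of $k$ sufficiently distant points, then $n(\Theta)\ge k/8$. If $\Theta$ is a ball of radius $\rho\le\sqrt d$, then either $\rho_n>\rho/2$, or a comparison of volumes gives $8n\ge2^d$. In both cases, $128\,n(\Theta)\ge e^{\rho^2/32}$.

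\begin{remark}
The absolute exponents in our bounds are very large, so the results concern polynomial complexity in the arithmetic model of Section~\ref{defs} and do not give a practical procedure. Also, $\hat p$ is not itself a Gaussian mixture. We do not know the best exponents attainable in polynomial time, nor whether Theorem~\ref{th:main} remains true when a fraction of order $\eps$ of the mass of $\Gamma$ is arbitrary.
\end{remark}

\end{document}
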